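# Fermionic Gaussian free field estimates and the order of the critical point of the planar random-cluster model with $q<1$

Claude

*Autonomous unpublished manuscript*

**Abstract.** The critical point of the random-cluster model on $\mathbb Z^2$ is conjectured to be $\sqrt q/(1+\sqrt q)$ also for $q<1$, where positive association fails. We prove this formula up to absolute multiplicative constants, uniformly in $q\in(0,1]$. Connection probabilities decay exponentially for $p\le c\sqrt q$, and there is a unique infinite cluster for $p\ge C\sqrt q$. For $q\ll p\le c\sqrt q$ we also show that the logarithm of the susceptibility is of order $p/q$. The proof contracts the cycles of a configuration and uses spanning-tree estimates, written in terms of the fermionic Gaussian free field, on each contracted cluster to control a multiscale induction. The bounds on the critical point extend to the triangular and hexagonal lattices.

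## 1 Introduction

**The random-cluster model and its critical point.** The random-cluster model gives a subgraph a weight $v=p/(1-p)$ for each edge and a weight $q$ for each cluster. It contains Bernoulli percolation and the graphical representations of the Ising and Potts models [Gri06]. For $q\ge1$, Beffara and Duminil-Copin [BDC12] proved that the transition on $\mathbb Z^2$ occurs at the self-dual point $v=\sqrt q$.

The same is conjectured for $q<1$; see [BCHS21, Section 1.1] and [KK26, Section 3]. In this range the FKG inequality fails, and percolation is not known to be monotone in $p$. One therefore has two thresholds. Let $p_c^-(q)$ be the largest number below which no infinite-volume measure percolates. Let $p_c^+(q)$ be the smallest number above which all of them percolate almost surely. Comparison with Bernoulli percolation gives
$$\frac q{1+q}\le p_c^-(q)\le p_c^+(q)\le\frac12 .$$

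Beffara, Faipeur and Oke [BFO25] improved both bounds by a finer comparison with product measures. At the self-dual point, Klausen and Kravitz [KK26] obtained a half-plane non-coexistence result, and the preprint [OAI26] establishes convergence of the interface to SLE. Without monotonicity, results at the self-dual point do not bound $p_c^-$ from below or $p_c^+$ from above. We know of no bound in the literature showing even that $p_c^+(q)\to0$ as $q\to0$.

**Spanning trees, forests and fermions.** For $q\ll v\ll1$ the model is locally close to the uniform spanning tree, and hence far from any product measure. Chiarini, Cipriani, Rapoport and Ruszel [CCRR23] study the spanning tree by writing its events as products of gradients of the fermionic Gaussian free field (fGFF). This turns probabilities into Green's function computations.

The limit $q\to0$ with $v=\beta q$ is the arboreal gas, which is a quartic perturbation of the fGFF [CJSSS04]. Its correlation length in the plane is predicted to be exponential in $\beta$ [CJSSS04], [BCHS21, Conjecture 1.7]. Polynomial decay of its connection probabilities was proved in [BCHS21].

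**Aim, results and novelty.** We determine the order of both thresholds, writing spanning-tree identities in the fermionic notation of [CCRR23]. Precise statements are given in Section 3.

**Theorem 1.1.** *There are absolute constants $c,C>0$ such that, for all $q\in(0,1]$,*
$$c\sqrt q\le p_c^-(q)\le p_c^+(q)\le C\sqrt q .$$

**Theorem 1.2.** *For $v\le c\sqrt q$, connection probabilities decay exponentially, and the mean cluster size lies between $\frac12e^{cv/q}$ and $e^{C(1+v/q)}$.*

The mechanism is as follows. Given its vertex set and its cycles, a cluster is a uniform spanning tree of the graph obtained by contracting those cycles. It therefore carries an fGFF. We follow an upper bound $a$ on the conductance of these graphs across an annulus, starting from $a\asymp v$. At each scale, new cycles raise the bound by a relative amount $O(a)$, while the splitting of clusters lowers it by a relative amount at least of order $q/a$. Splitting wins when $a\le c\sqrt q$.

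Several ingredients come from earlier work. Resampling a tree on its own vertex set was used for the arboreal gas by Halberstam and Hutchcroft [HH24]. The identity behind Lemma 4.1 is classical; see [KKW15]. The first step of Lemma 4.2 is a form of the circulation formula of [QQ82]. Averaging test functions over scales is the Mermin–Wagner device, and isolating defects scale by scale is standard in multiscale percolation. What we add are the bounds on cycles and crossings in Section 4.2, which hold for all boundary conditions and need no correlation inequality, and the induction that combines them.

**Open problems and further research.** We do not prove the exact formula for the critical point, nor that $p_c^-=p_c^+$. A next step would be to show $p_c^\pm(q)\sim\sqrt q$. With our method this would require the leading constants of the two competing effects.

**Structure of the paper.** Section 2 fixes notation and recalls the fGFF. Section 3 states the results, which are proved in Section 4. Section 5 treats other lattices.

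## 2 Notation and preliminaries

Throughout, $q\in(0,1]$ and $v=p/(1-p)>0$. The letters $c,C$ denote positive absolute constants that may change from line to line. Numbered constants are fixed.

**Boxes and squares.** Distances, diameters and closed balls $B(x,r)$ refer to the supremum norm on $\mathbb Z^2$. Vertex sets are identified with the graphs they induce. An *$\ell$-square* is a set $Q=\ell z+\{0,\dots,\ell-1\}^2$ with $z\in\mathbb Z^2$. We write $Q[r]$ for the set of vertices within distance $r\ell$ of $Q$. The $\ell$-squares split into $441$ *classes*, within each of which the sets $Q[10]$ are disjoint.

**The random-cluster model.** For a box $\Lambda$ and a partition $\pi$ of its boundary vertices, set
$$\phi^\pi_\Lambda(\omega)\propto v^{|\omega|}q^{k(\omega,\pi)},\qquad\omega\subseteq E(\Lambda).$$
Here $k(\omega,\pi)$ counts components after the identifications prescribed by $\pi$. The words *cluster* and *open cycle* always refer to $\omega$ itself, without these identifications. Edges outside $\Lambda$ are regarded as closed. We use four standard facts [Gri06].

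- **(F1)** Given the edges outside a sub-box $\Lambda'$, the law inside is $\phi^{\pi'}_{\Lambda'}$ for some $\pi'$.
- **(F2)** The factor $q^{k(\omega,\pi)}$ depends only on the partition of $\Lambda$ into clusters. Splitting one cluster in two multiplies it by $1$ or $q$.
- **(F3)** A given edge lies on an open cycle with probability at most $p\le v$.
- **(F4)** If $\pi$ is non-crossing, the dual configuration on the box of inner faces is a mixture of random-cluster measures with edge weight $q/v$ and cluster weight $q$.

An *infinite-volume measure* is a probability measure whose marginal on every box $\Lambda$ is a mixture of measures $\phi_\Lambda^\pi$ with $\pi$ non-crossing. This includes the limit measures and the DLR measures of [Gri06].

**Networks.** Let $H$ be a finite multigraph in which every edge has conductance $v$, and let $\Delta$ be its Laplacian. Put
$$Z(H)=\sum_{T\text{ spanning tree of }H}v^{|T|},\qquad \mathcal E_H(h)=v\sum_{e\in E(H)}(\nabla_eh)^2 .$$
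We write $H/O$ for $H$ with a vertex set $O$ identified to one point, and $H/F$ for $H$ with an edge set $F$ contracted. The number of independent cycles of a graph is denoted by $\operatorname{cyc}$.

### 2.1 The fermionic Gaussian free field

Let $O\neq\emptyset$ be such that $H/O$ is connected. Let $\Delta_O$ be the Laplacian with Dirichlet condition on $O$, and let $G_O=(-\Delta_O)^{-1}$. Take Grassmann generators $\psi_x,\bar\psi_x$ for $x\notin O$, and set them to zero on $O$. The fGFF state is
$$\langle F\rangle_O=\frac1{\det(-\Delta_O)}\Big(\prod_{x\notin O}\partial_{\bar\psi_x}\partial_{\psi_x}\Big)e^{(\psi,-\Delta_O\bar\psi)}F .$$
Its covariance is $\langle\psi_x\bar\psi_y\rangle_O=G_O(x,y)$, and its higher moments are determinants.

For a pair $e=\{x,y\}$ let $\zeta_e=(\psi_x-\psi_y)(\bar\psi_x-\bar\psi_y)$, and write $\zeta_F=\prod_{e\in F}\zeta_e$. Suppose that the pairs in $F$ form no cycle in $H/O$. Wick's theorem and the matrix-tree theorem then give
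$$\langle\zeta_F\rangle_O=\frac{Z(H/O/F)}{Z(H/O)}.\tag{2.1}$$
If $F$ consists of edges, this says that $v^{|F|}\langle\zeta_F\rangle_O=\mathbf P(F\subseteq T)$, where $T$ is the uniform spanning tree of $H/O$. This is the representation used in [CCRR23, Section 4.3]; see also [BCHS21, Appendix B].

## 3 Results

Our main result is uniform over all boundary conditions.

**Theorem 3.1 (Subcritical phase).** *There are absolute constants $c_*,C_*>0$ with the following property. Let $v\le c_*\sqrt q$ and $\xi=e^{C_*(1+v/q)}$. For every box $\Lambda\supseteq B(x,2n)$ and every $\pi$,*
$$\phi^\pi_\Lambda(x\text{ is connected to distance }n)\le3e^{-n/\xi}.$$

Duality gives the other side of the transition.

**Corollary 3.2 (Supercritical phase).** *Let $v\ge\sqrt q/c_*$. Under every infinite-volume measure there is almost surely exactly one infinite cluster, and the diameters of finite clusters have exponential tails.*

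Theorem 1.1 follows from these two statements. The next result shows that $\log\xi$ has the right order, and completes Theorem 1.2. Let $\mathcal C_x$ denote the cluster of $x$.

**Theorem 3.3 (Susceptibility).** *If $v\le c_*\sqrt q$, every infinite-volume measure satisfies*
$$\tfrac12e^{cv/q}\le\mathbb E|\mathcal C_x|\le e^{C(1+v/q)} .$$

For $v=\beta q$, this is the exponential order in $\beta$ predicted for the arboreal gas.

## 4 Proofs

We first prove two estimates for the fGFF on an arbitrary graph, and transfer them to the random-cluster model in Section 4.2. Section 4.3 shows that a conductance bound $a$ persists, up to a constant factor, for $c/a$ scales. Section 4.4 shows that it halves within $C(1+a/q)$ scales.

### 4.1 Auxiliary results

Let $H$ be connected, with vertex set $V$. For $\emptyset\ne A\subsetneq V$ put
$$\nu_H(A)=Z(A)Z(V\setminus A)/Z(H).$$

**Lemma 4.1 (Cuts).** *Let $h:V\to\mathbb R$ and $x,y\in V$. Let $\mathcal A$ be the family of sets $A$ with $x\in A$ and $y\notin A$ such that $\nabla_eh\ne0$ for some edge $e$ between $A$ and $V\setminus A$. Then*
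$$(h(x)-h(y))^2\le\mathcal E_H(h)\sum_{A\in\mathcal A}\nu_H(A).$$

*Proof.* Fix a vertex $o$, and write $g(A)=\sum_{z\in A}g(z)$. We claim that, for $g,g'$ of zero sum,
$$\big\langle(g,\psi)(g',\bar\psi)\big\rangle_{\{o\}}=\frac12\sum_A\nu_H(A)\,g(A)\,g'(A).$$
For $g=g'=\delta_z-\delta_{z'}$ this is (2.1), because spanning trees of $H/\{z,z'\}$ are the two-component forests separating $z$ from $z'$. The general case follows by polarization.

Take $g=-\Delta h$, so that $G_{\{o\}}g=h-h(o)$. Choose first $g'=\delta_x-\delta_y$ and then $g'=g$. Using $g(V\setminus A)=-g(A)$, we get
$$\sum_{A\ni x,\,A\not\ni y}\nu_H(A)g(A)=h(x)-h(y),\qquad\sum_{A\ni x,\,A\not\ni y}\nu_H(A)g(A)^2\le\mathcal E_H(h).$$
Since $g(A)$ is the flux of $h$ across the boundary of $A$, only sets in $\mathcal A$ contribute. The Cauchy–Schwarz inequality concludes. ∎

Now assume only that $H/O$ is connected. A *handle* of $O$ is an edge set $D$ that forms a cycle in $H/O$. In $H$, it is either a path with only its ends in $O$, or a cycle with at most one vertex in $O$. Put
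$$\mu_O(D)=v^{|D|}Z(H/O/D)/Z(H/O).$$
Let $\operatorname{osc}_h(D)$ be the difference between the maximum and the minimum of $h$ on the vertices of $D$.

**Lemma 4.2 (Handles).** *For every $h:V\to[0,1]$, not necessarily constant on $O$,*
$$\sum_D\mu_O(D)\operatorname{osc}_h(D)^3\le108\,\mathcal E_H(h).$$

*Proof.* Self-loops of $H$ do not contribute, so we discard them. Let $d(x)=v\deg(x)$. Give a walk with vertices $x_0,\dots,x_n$ the weight $v^n/\prod_{0<i<n}d(x_i)$. Let $\mathbf n$ be the resulting measure on *excursions*, that is, walks of positive length whose ends lie in $O$ and whose other vertices do not. By reversibility, the $\mathbf n$-mean number of steps taken from any vertex $x$ is $d(x)$.

**Step 1.** Erase the cycles of an excursion in chronological order, viewing it in $H/O$. We claim that the $\mathbf n$-mean number of times a handle $D$ is erased is at least $\mu_O(D)$.

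Let $\gamma$ be a self-avoiding path from $O$ through $y_1,\dots,y_r\notin O$. Consider the walks that do not return to $O$ and have loop-erasure $\gamma$, each followed by one prescribed step. Decomposing at the last visits to $y_1,\dots,y_r$ shows that their total weight is
$$v^{r+1}\prod_{i=1}^rG_{O\cup\{y_1,\dots,y_{i-1}\}}(y_i,y_i)=v^{r+1}\Big\langle\prod_{i=1}^r\psi_{y_i}\bar\psi_{y_i}\Big\rangle_O=v^{r+1}\langle\zeta_\gamma\rangle_O=v\,\mathbf P(\gamma\subseteq T).$$

Orient $D$. For a vertex $y$ of $D$ in $H/O$, let $e_y$ be the edge of $D$ leading into $y$. Sum the last display over the paths $\gamma$ that first meet $D$ at $y$ and then follow all of $D\setminus e_y$, with prescribed step $e_y$. The result is $\mu_O(D)$ times the probability that, in the uniform spanning tree of $H/O/D$, the path from $O$ arrives at $D$ at $y$. If $D$ passes through $O$, only $y=O$ occurs. Summing over $y$ proves the claim.

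**Step 2.** Let $I=[s,s+\delta]$. Let $N_I$ count the passages of a walk between $\{h\le s\}$ and $\{h\ge s+\delta\}$, in either direction. The total weight of the walks from one of these sets to the other, with no inner vertex in either, is their effective conductance. By the Dirichlet principle,
$$\mathbf n(N_I)\le2\delta^{-2}\mathcal E_H(h_I),$$
where $h_I$ is $h$ truncated to $I$.

Put $I'=I+\delta$. Deleting a closed subwalk increases neither $N_I$ nor $N_{I'}$. Suppose that the subwalk is based at $z$ and visits both $\{h\le s\}$ and $\{h\ge s+2\delta\}$. Its deletion then lowers $N_{I'}$ if $h(z)\le s+\delta$, and lowers $N_I$ otherwise. If the final handle, through $O$, visits both sets, it has $N_I\ge1$ itself. Hence at most $N_I+N_{I'}$ erased handles visit both sets.

Sum over $s\in\delta\mathbb Z$ and use $\sum_I\mathcal E_H(h_I)\le\mathcal E_H(h)$. This gives
$$\mu_O(\operatorname{osc}_h\ge3\delta)\le4\delta^{-2}\mathcal E_H(h).$$
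Integrating $3t^2\mu_O(\operatorname{osc}_h\ge t)$ over $t\in(0,1]$ finishes the proof. ∎

### 4.2 Cycles and crossings

Call a vertex *$\ell$-large* if its cluster has diameter at least $\ell$, and let $\mathcal L_\ell$ be the set of such vertices. Whether $x\in\mathcal L_\ell$ is determined by the edges in $B(x,\ell)$.

**Definition 4.3.** A *cutoff* for an $\ell$-square $Q$ is a function $f:\mathbb Z^2\to[0,1]$ that equals $1$ on $Q[1]$, vanishes outside $Q[2]$, and is constant on every open cycle contained in $Q[10]$. The square is *$a$-insulated* if it has a cutoff with $\mathcal E_{\mathcal L_\ell}(f)\le a$.

This property depends only on the edges in $Q[10]$, and only through the open cycles there and the set $\mathcal L_\ell\cap Q[3]$.

**Lemma 4.4 (Long cycles).** *For every box $\Lambda\supseteq Q[10]$ and every $\pi$,*
$$\phi^\pi_\Lambda\big(Q\text{ is }a\text{-insulated, and some open cycle meets }Q\text{ and leaves }Q[2]\big)\le Ca .$$

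*Proof.* Condition on the partition of $\Lambda$ into clusters and on the open cycles in $Q[10]$. These data decide whether $Q$ is $a$-insulated. Assume that it is, fix a corresponding cutoff $f$, and put $h=f\mathbf 1_{\mathcal L_\ell}$. Then $\sum_S\mathcal E_S(h)\le a$, where $S$ runs over the clusters.

For $t\in(0,1)$, let $\mathcal K_t$ be the union of the open cycles that lie in $Q[10]$ or in $\{h\le t\}$. The function $h\vee t$ is constant on the components of $\mathcal K_t$. Put
$$n(t)=\operatorname{cyc}(\omega/\mathcal K_t)=\operatorname{cyc}(\omega)-\operatorname{cyc}(\mathcal K_t).$$

The *core* of a connected graph is its largest subgraph of minimum degree at least two. It is connected or empty. Cutting the core at its vertices of degree at least three divides it into paths and cycles. Those pieces whose edges are not bridges will be called *ears*. The components of $\omega/\mathcal K_t$ have at most $3n(t)$ ears in total. Let $X_t$ be the sum of $\operatorname{osc}_{h\vee t}(D)^3$ over these ears $D$.

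**Step 1: $\mathbb EX_t\le108a$.** Fix a cluster $S$. Condition further on $\mathcal K_t$ and on the edges outside $S$. What remains is a connected spanning subgraph $\eta$ of $H=S/\mathcal K_t$, with weight $v^{|\eta|}$, restricted to be compatible with the conditioning.

Given an ear $D$ of $\eta$, delete one of its edges and let $K$ be the core of the result. Let $O$ be the vertex set of $K$, or one fixed vertex if $K$ is empty. Then $D$ is a handle of $O$, and $\eta$ is the union of $K$, $D$ and a spanning tree of $H/O/D$. The graphs $\eta$ that produce a given pair $(K,D)$ thus have total weight at most
$$W(K)\mu_O(D),\qquad\text{where } W(K)=v^{|K|}Z(H/O).$$

Now $W(K)$ is the total weight of the connected spanning subgraphs of $H$ with core $K$. All of these are compatible with the conditioning. Indeed, the corresponding configurations have the same clusters as $\omega$, contain $\mathcal K_t$, and have no cycle that $\omega$ does not have. So $\sum_KW(K)$ is at most the conditional partition function. Sum over $D$ using Lemma 4.2, then over $K$ and $S$.

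**Step 2: a lower bound on $X_t$.** Let $t\le1/4$ and $s\in[t,2t]$. Say that an edge *crosses* $s$ if $h\le s$ at exactly one of its ends. No edge of $\mathcal K_t$ does so.

Delete one edge from every ear that has an edge crossing $s$. Each remaining cycle of $\omega$ lies in $\{h\le s\}$ or in $\{h>s\}\subseteq Q[2]$, and hence in $\mathcal K_{2t}$. So at least $n(2t)$ edges were deleted. Integrating over $s$ gives $\sum_D\operatorname{osc}_{h\vee t}(D)\ge t\,n(2t)$. When $n(2t)\ge1$, Hölder's inequality yields
$$X_t\ge\frac{t^3\,n(2t)^3}{9\,n(t)^2}.$$

**Step 3: conclusion.** A cycle as in the statement has an edge crossing $1/2$, so $n(1/2)\ge1$. Let $i\ge1$ be minimal with $n(2^{-i-1})\le16\,n(2^{-i})$. It exists because $n$ is bounded. Then $n(2^{-i})\ge16^{i-1}$, and Step 2 gives $X_{2^{-i-1}}\ge c2^i$. By Step 1 and Markov's inequality, the probability that this holds for some $i$ is at most $Ca\sum_i2^{-i}$. ∎

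Let $N(Q)$ be the number of clusters of $\omega$ restricted to $Q[10]$ that meet $Q$ and leave $Q[3]$.

**Lemma 4.5 (Crossings).** *Under every $\phi^\pi_{Q[10]}$,*
$$\mathbb E\big[N(Q);\,Q\text{ is }a\text{-insulated}\big]\le Ca/q .$$

*Proof.* Let $O_0=Q\cup(Q[10]\setminus Q[3])$. Let $U$ be the set of vertices connected to $O_0$, and $\mathcal K$ the union of all open cycles. Condition on $U$, on $\mathcal K$, and on the edges outside $U$.

If a cutoff has non-zero gradient on an edge, both ends are at distance at least $\ell$ from $O_0$. If they lie in $U$, they are therefore $\ell$-large. So it suffices to bound the conditional mean of $N(Q)$ when there is a cutoff $h$ with $\mathcal E_U(h)\le a$. This condition depends only on $U$ and $\mathcal K$.

Let $H=U/\mathcal K$, and let $O$ be the image of $O_0$. The configuration is a spanning forest of $H$ in which every tree meets $O$. Its *skeleton* $K$ is obtained by repeatedly deleting leaves outside $O$. All forests with skeleton $K$ induce the same partition of $O$, so they share a value $k(K)$ of $k(\omega,\pi)$. Their total weight is
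$$W(K)=q^{k(K)}v^{|K|}Z\big(H/(O\cup V(K))\big).$$

Cut $K$ into *segments* at the vertices of $O$ and at the vertices of degree at least three. Removing a segment $D$ leaves another skeleton $K'$, and $D$ is a handle of $O'=O\cup V(K')$. By (F2),
$$W(K)\le q^{-1}W(K')\mu_{O'}(D).$$
Lemma 4.2 now gives $\mathbb E\sum_D\operatorname{osc}_h(D)^3\le108a/q$, where the sum runs over segments.

It remains to show that each tree counted by $N(Q)$ contributes at least $1/128$ to this sum. Its skeleton has a segment on which $h$ crosses $1/2$. Start along this segment in a fixed direction. At each branch point continue along a uniformly chosen other segment, and stop on reaching $O$. Since $h\in\{0,1\}$ on $O$, the oscillations of the visited segments add up to at least $1/2$.

Let $\theta(D)$ be the probability of visiting $D$. Among the segments reached after $g$ choices, $\theta\le2^{-g}$ and $\sum\theta\le1$. Thus $\sum_D\theta(D)^{3/2}\le4$, and Hölder's inequality gives
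$$\tfrac18\le\Big(\sum_D\theta(D)\operatorname{osc}_h(D)\Big)^3\le16\sum_D\operatorname{osc}_h(D)^3 .\qquad∎$$

### 4.3 Propagation of insulation

Fix $\kappa=10^{-6}$, $b=10^{18}$ and $\varepsilon=b^{-1000}$. Our induction hypothesis is
$$\mathbf I(\ell,a):\qquad\phi^\pi_{Q[10]}(Q\text{ is not }a\text{-insulated})\le\varepsilon\quad\text{for all }\ell\text{-squares }Q\text{ and all }\pi .$$

Fix $\ell$ and $a$. Write $\mathcal L=\mathcal L_\ell$ and $\ell_j=b^j\ell$, and call the $\ell_j$-squares *squares of level $j$*.

**Good squares.** A square $R$ of level $0$ is *good* if it is $a$-insulated. In that case we select a corresponding cutoff $f_R$, by a fixed rule using only the open cycles in $R[10]$ and the set $\mathcal L\cap R[3]$. A square $Q$ of level $j\ge1$ is *good* if the following three conditions hold. Squares that are not good are *bad*.

- **(G1)** Any two bad squares $R,R'\subseteq Q[8]$ of level $j-1$ satisfy $R[10]\cap R'[10]\neq\emptyset$. In particular, the union of all such squares has diameter less than $21\ell_{j-1}$.
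- **(G2)** No open cycle in $Q[10]$ meets a good square $R\subseteq Q[8]$ of level $j-1$ and leaves $R[2]$.
- **(G3)** $\sum_{i<j}b^{2(i-j)}M_i\le\kappa$, where $M_i$ is the number of bad squares of level $i$ in $Q[8]$.

By induction, the status of $Q$ depends only on the edges in $Q[10]$.

**Edge lengths.** We now collapse the bad squares and compensate in a collar around them. Define
$$w_j(x)=\begin{cases}0&\text{if }x\in R[2]\text{ for some bad square }R\text{ of level }j,\\2&\text{if not, but }x\in R[100]\text{ for some such }R,\\1&\text{otherwise.}\end{cases}$$
For an edge $e=\{x,y\}$ set
$$\rho_0(e)=3\ell\max_{R\text{ good of level }0}|\nabla_ef_R|,\qquad\rho_{j+1}(e)=\min\{w_j(x),w_j(y)\}\,\rho_j(e),$$
where an empty maximum is zero. Define a measure on vertices by
$$\sigma_j(x)=v\sum_{e\ni x,\ e\subseteq\mathcal L}\rho_j(e)^2 .$$
Then $\sigma_{j+1}\le w_j^2\sigma_j$. All these objects are functions of the open cycles and of $\mathcal L$.

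**Lemma 4.6.** *Let $j\ge1$.*

1. *Consider a lattice path from $x$ to $y$ inside the union of the sets $Q[3]$ over good squares $Q$ of level $j$. Its $\rho_j$-length is at least $|x-y|-35\ell_{j-1}$.*

*If $Q$ is a good square of level $j$, then also:*

2. *$\rho_j$ vanishes on every open cycle in $Q[10]$ that meets $Q[3]$.*
3. *$\sigma_j(Q')\le1800a\ell_j^2$ for every square $Q'\subseteq Q[2]$ of level $j$.*
4. *$Q$ has a cutoff $f_Q$ such that $\mathcal E_U(f_Q)\le4\ell_j^{-2}\sigma_j(U\cap Q[2])$ for all $U\subseteq\mathcal L$.*

*In particular, every good square $Q$ of any level satisfies $\mathcal E_{\mathcal L}(f_Q)\le C_0a$ for an absolute constant $C_0$, and is $C_0a$-insulated.*

*Proof.* We begin with three facts about level $0$.

- A path that starts in a good square $R$ and moves a distance $3\ell$ takes $f_R$ from $1$ to $0$. Hence a path inside good squares has $\rho_0$-length at least $|x-y|-3\ell$.
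- An open cycle of diameter at most $5\ell$ that meets $R[2]$ lies in $R[10]$. Hence $\rho_0$ vanishes on all open cycles of diameter at most $5\ell$.
- At most $49$ cutoffs vary on edges touching a given square $R$. Hence $\sigma_0(R)\le900a\ell^2$ for every $R$, good or bad.

We proceed by induction on $j$.

**Item 1.** Write $\lambda=\ell_{j-1}$ and $w=w_{j-1}$. Suppose that $w(z)=0$ at a vertex $z$ of the path. By (G1), $w$ has no zero at a distance in $(25\lambda,\ell_j]$ from $z$. Consequently $w=2$ at all distances in $[26\lambda,98\lambda]$ from $z$.

Let $z_1$ be the first zero of $w$ on the path, and $z_1'$ the last zero within distance $25\lambda$ of $z_1$. Let $z_2$ be the first zero after $z_1'$, and continue in this way up to $z_n,z_n'$. Put $z_0'=x$ and $z_{n+1}=y$.

Strictly between $z_i'$ and $z_{i+1}$, the path stays in good squares of level $j-1$, and $\rho_j\ge\rho_{j-1}$ there. By induction, this piece has $\rho_{j-1}$-length at least $|z_i'-z_{i+1}|-5\lambda$. For $1\le i<n$ it also crosses the annulus around $z_i$ on which $\rho_j=2\rho_{j-1}$, which adds more than $30\lambda$. The total $\rho_j$-length is therefore at least
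$$|x-y|-25n\lambda-5(n+1)\lambda+30(n-1)\lambda=|x-y|-35\lambda .$$

**Item 2.** If the cycle meets a good square $R\subseteq Q[8]$ of level $j-1$, it lies in $R[2]$ by (G2). Then $\rho_{j-1}$ vanishes on it by induction. Otherwise (G1) and connectedness confine the cycle to the bad squares in $Q[8]$, where $w_{j-1}=0$.

**Item 3.** For $i<j$, at most $201^2M_i$ squares of level $i$ in $Q'$ have $w_i=2$. Each of them is good, so its $\sigma_i$-mass is at most $1800a\ell_i^2$. Hence, by (G3),
$$\sigma_j(Q')\le900a\ell_j^2+3\cdot201^2\cdot1800a\sum_{i<j}M_i\ell_i^2\le1800a\ell_j^2 .$$

**Item 4.** Let $d(x)$ be the $\rho_j$-distance from $Q[1]$ to $x$, and put $f_Q=(1-2d/\ell_j)_+$. By item 1 it vanishes outside $Q[2]$, and by item 2 it is a cutoff. The energy bound follows from $|\nabla_ef_Q|\le2\rho_j(e)/\ell_j$. ∎

Let $p_j$ be the supremum of $\phi^\pi_{Q[10]}(Q\text{ is bad})$ over all squares $Q$ of level $j$ and all $\pi$.

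**Proposition 4.7.** *There is an absolute constant $C_1$ with the following property. If $\mathbf I(\ell,a)$ holds, $k\ge1$ and $C_1ak\le\varepsilon/4$, then*
$$p_j\le2^{-j}\varepsilon+C_1a\qquad(0\le j\le k).$$
*In particular, $\sum_{j\le k}p_j\le3\varepsilon$.*

*Proof.* Denote the asserted bound by $P_j$. It holds for $j=0$. Assume it for all levels below $j$.

By (F1), condition (G1) fails with probability at most
$$(17b)^4p_{j-1}^2\le(17b)^4\cdot4\varepsilon P_j\le P_j/4 .$$

By Lemmas 4.4 and 4.6, condition (G2) fails with probability at most $(17b)^2CC_0a$. Choose $C_1$ so that this is at most $C_1a/2\le P_j/2$.

For (G3), note that $Q[8]$ contains $n_i=289b^{2(j-i)}$ squares of level $i$. By (F1), the number of bad ones in each of the $441$ classes is stochastically dominated by a binomial variable with parameter $p_i$. Therefore
$$\|(M_i-n_ip_i)_+\|_2\le21\sqrt{n_ip_i}=357\,b^{j-i}\sqrt{p_i}.$$
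Moreover $289\sum_{i<j}p_i\le\kappa/2$. The inequalities of Chebyshev, Minkowski and Cauchy–Schwarz now bound the probability that (G3) fails by
$$\Big(\frac{714}\kappa\sum_{i<j}b^{i-j}\sqrt{p_i}\Big)^2\le\frac{(714/\kappa)^2}{b-1}\sum_{i<j}b^{i-j}p_i\le P_j\sum_{r\ge1}(2/b)^r\le P_j/4 .$$
The three bounds add up to $P_j$. ∎

### 4.4 The renormalization step

**Proposition 4.8.** *There are absolute constants $c_2,C_2>0$ such that, for $a\le c_2\sqrt q$ and $m=\lceil C_2a/q\rceil$,*
$$\mathbf I(\ell,a)\quad\Longrightarrow\quad\mathbf I(b^{2m}\ell,a/2).$$

*Proof.* Put $k=2m$. Let $Q$ be a square of level $k$, and work under $\phi^\pi_\Lambda$ with $\Lambda=Q[10]$. Let $\mathcal K$ be the union of all open cycles, and let $\mathcal G=(\mathcal K,\mathcal L)$. The status of $Q$ and the measure $\sigma=\sigma_k\mathbf 1_{Q[2]}$ are functions of $\mathcal G$. In Steps 1 to 3 we work on the event that $Q$ is good, so that $\sigma(\Lambda)\le Ca\ell_k^2$.

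**Step 1: test functions.** Suppose that $\sigma(u)>0$, and let $R_i$ be the square of level $i$ containing $u$. For $i<k$ we have $w_i(u)>0$, so all squares of level $i$ in $R_i[2]$ are good.

We claim that $f_{R_i}$ is constant on *every* open cycle in $\Lambda$. It suffices to consider a cycle through some $y\in R_i[2]$. The squares $Y_s$ of levels $i\le s<k$ that contain $y$ are good. Apply (G2) successively to $Q,Y_{k-1},\dots,Y_{i+1}$. This confines the cycle to $Y_i[2]\subseteq R_i[10]$, and the claim follows.

For $s>i$ we have $f_{R_s}=1$ on $R_i[3]$, so these cutoffs vary on disjoint sets of edges. Put $h_u=m^{-1}\sum_{i=0}^{m-1}f_{R_i}$. This function is constant on the components of $\mathcal K$, and
$$h_u=1\text{ on }B(u,\ell),\qquad h_u=0\text{ outside }B(u,3\ell_{m-1}),\qquad\mathcal E_{\mathcal L}(h_u)\le C_0a/m.\tag{4.1}$$

**Step 2: spread clusters.** Call a cluster $S$ with $\sigma(S)>0$ *spread* if $\sigma(S\cap B(u,\ell_m))\le\sigma(S)/2$ for all $u$. Otherwise call it *concentrated*.

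Given $\mathcal G$, a compatible partition of $\Lambda$ into clusters has probability proportional to $q^{k(\omega,\pi)}\prod_SZ(S/\mathcal K)$. Let $A$ be a proper subset of $S$ that corresponds to a vertex set of $S/\mathcal K$. Call $A$ *admissible* if both $A$ and $S\setminus A$ have diameter at least $\ell$. Splitting $S$ along an admissible set preserves $\mathcal G$. Writing $\nu_S=\nu_{S/\mathcal K}$, we obtain from (F2) that
$$\mathbb P(A\text{ and }S\setminus A\text{ are clusters}\mid\mathcal G)\ge q\,\nu_S(A)\,\mathbb P(S\text{ is a cluster}\mid\mathcal G).$$

The adjacency graph of the clusters is planar. So for each $t>0$, the number of ordered adjacent pairs of clusters of mass above $t$ is at most six times the number of such clusters. Integrating over $t$, the sum of $\min\{\sigma(A),\sigma(B)\}$ over ordered adjacent pairs of clusters is at most $6\sigma(\Lambda)$. Hence
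$$\mathbb E\Big[\sum_S\ \sum_{A\text{ admissible}}\nu_S(A)\min\{\sigma(A),\sigma(S\setminus A)\}\ \Big|\ \mathcal G\Big]\le\frac{6\sigma(\Lambda)}q.\tag{4.2}$$

Now let $S$ be spread. Since $\sigma(S)>0$, we have $S\subseteq\mathcal L$. Take $u,y\in S$ with $\sigma(u)>0$ and $|u-y|>\ell_m$. By (4.1), both ends of any edge with $\nabla h_u\ne0$ are at distance at least $\ell$ from $u$ and from $y$. The sets that appear in Lemma 4.1, applied to $h_u$ on $S/\mathcal K$, are therefore admissible. That lemma gives
$$\sum_{A\text{ admissible},\ u\in A,\ y\notin A}\nu_S(A)\ge\frac m{C_0a}.$$

Multiply by $\sigma(u)\sigma(y)$ and sum over such pairs, whose total mass is at least $\sigma(S)^2/2$. Since
$$\min\{\sigma(A),\sigma(S\setminus A)\}\ge\frac{\sigma(A)\,\sigma(S\setminus A)}{\sigma(S)},$$
the inner sum in (4.2) is at least $m\sigma(S)/(2C_0a)$. We conclude that
$$\mathbb E\Big[\sum_{S\text{ spread}}\sigma(S);\ Q\text{ good}\Big]\le\frac{Ca}{qm}\,a\ell_k^2.\tag{4.3}$$

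**Step 3: concentrated clusters.** We have $\sigma\le4^m\sigma_m$, and $\sigma$ vanishes on bad squares of level $m$. A ball $B(u,\ell_m)$ meets at most nine squares of level $m$. By Lemma 4.6, a concentrated cluster thus satisfies
$$\sigma(S)\le C4^ma\ell_m^2=C(4/b^2)^m\,a\ell_k^2 .$$

By (G1), a cluster of diameter at least $\ell_k$ that meets $Q[2]$ also meets a good square $R\subseteq Q[3]$ of level $k-1$, and it leaves $R[3]$. The number of such clusters is therefore at most $\sum_RN(R)\mathbf 1_{\{R\text{ good}\}}$. By (F1) and Lemmas 4.5 and 4.6, this sum has mean at most $Ca/q$. Since $(4/b^2)^m\le1/m$, the concentrated clusters of diameter at least $\ell_k$ also obey the bound (4.3).

**Step 4: conclusion.** Combine Steps 2 and 3 with item 4 of Lemma 4.6, taking $U=\mathcal L_{\ell_k}$. This gives
$$\mathbb E\big[\mathcal E_{\mathcal L_{\ell_k}}(f_Q);\ Q\text{ good}\big]\le\frac{Ca^2}{qm}.$$
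By Markov's inequality, $Q$ fails to be $(a/2)$-insulated with probability at most $p_k+Ca/(qm)$. Choose $C_2$ so that the second term is at most $\varepsilon/2$. Then choose $c_2$ so that
$$C_1ak\le2C_1\big(a+C_2a^2/q\big)\le2C_1(c_2+C_2c_2^2)\le\varepsilon/4 .$$
This is the only place where the relation between $a$ and $\sqrt q$ is used. Since $k\ge2$, Proposition 4.7 gives $p_k\le\varepsilon/2$. ∎

### 4.5 Proofs of Theorem 3.1 and Corollary 3.2

*Proof of Theorem 3.1.* Let $Q$ be a single vertex. The indicator of $Q[1]$ is a cutoff unless one of the $12$ edges leaving $Q[1]$ lies on an open cycle. By (F3),
$$\mathbf I(1,12v)\text{ holds whenever }12v\le\varepsilon.\tag{4.4}$$

Choose $c_*$ with $12c_*\le\min\{\varepsilon,c_2\}$. Starting from (4.4), apply Proposition 4.8 until the bound $Ca/q$ of Lemma 4.5 is at most $\varepsilon$. This takes at most $C+C\log(1+v/q)$ steps. The successive values of $a$ form a geometric sequence, so the values of $m$ add up to at most $C(1+v/q)$. We obtain a scale $\ell\le e^{C(1+v/q)}$ at which
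$$\phi^\pi_{Q[10]}(N(Q)\ge1)\le2\varepsilon\qquad\text{for all }\ell\text{-squares }Q\text{ and all }\pi .$$

Let $n\ge11\ell$ and $r=\lfloor n/\ell\rfloor$. Take an open path from $x$, stopped on reaching distance $n$. The squares it visits contain a self-avoiding chain of $r$ neighbouring squares, starting with the square of $x$. Each of them satisfies $N(Q)\ge1$ and $Q[10]\subseteq\Lambda$.

There are at most $8^r$ such chains, and each contains at least $r/441$ squares of one class. By (F1), the connection probability is at most $8^r(2\varepsilon)^{r/441}\le e^{-r}$. Thus it is at most $3e^{-n/(11\ell)}$ for every $n$. ∎

*Proof of Corollary 3.2.* The dual edge weight satisfies $q/v\le c_*\sqrt q$. By (F4) and Theorem 3.1, the diameters of dual clusters have exponential tails. A dual cycle of diameter $d$ surrounding $x$ lies within distance $d$ of $x$. So the probability that $x$ is surrounded by an open dual cycle of diameter at least $n$ decays exponentially in $n$.

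This gives the tail bound for finite clusters. It also gives an infinite cluster almost surely, because otherwise every box would be surrounded by an open dual cycle. Finally, all dual clusters are finite, so every box is surrounded by an open primal cycle. Hence the infinite cluster is unique. ∎

### 4.6 Proof of Theorem 3.3

The upper bound follows by summing the estimate of Theorem 3.1. For the lower bound we may assume that $v/q$ exceeds a large absolute constant, since $|\mathcal C_x|\ge1$.

By (F4) and (4.4), Proposition 4.7 applies to the dual model with $\ell=1$, $a=12q/v$ and $k=\lfloor cv/q\rfloor$. Let $u$ be a face incident to $x$, and let $R_j$ be the dual square of level $j$ containing $u$. Consider the following event:

- for each $j\le k$, all squares of level $j$ in $R_j[21]$ are good;
- there is no open dual cycle in $B(u,5)$.

By Proposition 4.7 and (F3), it has probability at least $1-43^2\cdot3\varepsilon-Cq/v\ge1/2$.

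Suppose that this event occurs and that $\operatorname{diam}\mathcal C_x<b^k$. Then an open dual cycle $\gamma$ of diameter at most $b^k$ surrounds $x$. We claim that $\operatorname{diam}\gamma\le5b^j$, with $1\le j\le k$, implies $\operatorname{diam}\gamma\le5b^{j-1}$.

Indeed, $\gamma\subseteq R_j[5]$. If $\gamma$ met only bad squares of level $j-1$, its diameter would be less than $21b^{j-1}$ by (G1). It would then lie in $R_{j-1}[21]$, which contains no bad square of that level. So $\gamma$ meets a good square of level $j-1$, and (G2) proves the claim.

Iterating gives $\gamma\subseteq B(u,5)$, a contradiction. Hence $|\mathcal C_x|\ge b^k$ with probability at least $1/2$. ∎

## 5 Towards universality

The proof of Theorem 3.1 uses three properties of the lattice.

**Ingredient 1: short edges.** The vertex set is $\mathbb Z^2$, and every edge has length one in the supremum norm.

**Ingredient 2: bounded degree.** This determines the constant $12$ in (4.4).

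**Ingredient 3: planarity.** This is used only to count adjacent clusters in (4.2).

The triangular lattice has these properties when drawn as $\mathbb Z^2$ with one family of diagonals added; the constant $12$ then becomes $22$. The hexagonal lattice has them when drawn as the brick-wall subgraph of $\mathbb Z^2$. Theorem 3.1 therefore holds on both lattices. They are dual to each other, so Corollary 3.2 and Theorem 1.1 hold on both as well.
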